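\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\HH}{\mathbf H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\gp}[1]{\langle #1\rangle}

\begin{document}

\title{A continuum of hyperbolic manifolds in one homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed hyperbolic $3$--manifold $M$ and a continuum of pairwise nonhomeomorphic complete hyperbolic $4$--manifolds homotopy equivalent to $M$. The same is done for a closed surface and for a finite graph. We also find a closed hyperbolic $3$--manifold whose homotopy type contains infinitely many nonhomeomorphic convex cocompact hyperbolic $4$--manifolds.
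\end{abstract}

\maketitle

\section{Introduction}

In this paper a {\it hyperbolic manifold} is the quotient of real hyperbolic space by a torsion-free discrete group of orientation-preserving isometries. Such a manifold is aspherical, so fixing its fundamental group fixes its homotopy type. How many hyperbolic $n$--manifolds, up to homeomorphism, can one homotopy type contain?

For $n=3$ and a finitely generated group the number is finite, by the tameness theorem~\cite{Ag1,CG} together with~\cite{Swa}. In higher dimensions Belegradek~\cite{Bel}, extending work of Kapovich~\cite{Kap1}, proved finiteness for two coarser equivalence relations. Suppose that $\pi$ has a finite classifying space and no splitting over a virtually nilpotent subgroup. Then the hyperbolic $n$--manifolds with fundamental group $\pi$ form finitely many classes under homotopy equivalences that preserve intersection numbers, and finitely many under those that preserve the stable tangent bundle.

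The basic example is $\pi=\pi_1(M)$, where $M$ is a closed hyperbolic manifold of dimension $\ge3$. Here the discrete faithful representations form a compact set modulo conjugation, and only finitely many of the quotients are total spaces of orientable vector bundles over $M$~\cite{Bel}. It is natural to ask whether this compactness also bounds the number of homeomorphism types. We show that the number can be as large as the cardinality of the space of representations.

\begin{thm}\label{intro:continuum}
There is a closed hyperbolic $3$--manifold $M$ and a family of $2^{\aleph_0}$ hyperbolic $4$--manifolds homotopy equivalent to $M$, no two of which are properly homotopy equivalent. In particular, no two are homeomorphic.
\end{thm}

Each of these manifolds contains $M\times\R$ as an open subset whose inclusion is a homotopy equivalence. So they all lie in one class for both relations of~\cite{Bel}.

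\begin{thm}\label{intro:surface}
Theorem~\ref{intro:continuum} also holds with $M$ replaced by a suitable closed orientable surface, or by a suitable finite graph.
\end{thm}

There are only countably many compact manifolds~\cite{CK}, so all but countably many members of these families fail to be interiors of compact manifolds. However, finiteness cannot be restored by excluding such behavior.

\begin{thm}\label{intro:convex}
There is a closed hyperbolic $3$--manifold $M$ and infinitely many convex cocompact hyperbolic $4$--manifolds homotopy equivalent to $M$, no two of which are properly homotopy equivalent.
\end{thm}

The homeomorphism type of a convex cocompact manifold is stable under small deformations. Hence, for this $M$, the convex cocompact part of the compact space of discrete faithful representations has infinitely many components.

We know of no example in the literature of a finitely generated group carried by uncountably many hyperbolic manifolds, or of a group satisfying the hypotheses of~\cite{Bel} that is carried by infinitely many of one dimension. The groups in~\ref{intro:continuum} and~\ref{intro:surface} contain parabolic isometries. Our method depends on knotted curves in the sphere at infinity, and says nothing about $n\ge5$.

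The idea is to make the topology of a $4$--manifold record the geometry of a $3$--manifold. Infinitely many successive Dehn fillings give a continuum of punctured torus groups acting on $\HH^3$, all with homeomorphic quotients. We combine each of them with one fixed finitely generated free group $\Phi$ acting on $\HH^4$. The limit set of $\Phi$ follows a line from which an infinite row of loops is hung. Each loop is knotted around one of the filled cusps. The hyperbolic volume of the complement of this knot depends on the filling coefficient, and it can be recovered from the fundamental group at infinity of a covering space. Finally, we add reflections to enlarge the free product to the group of a closed $3$--manifold.

\paragraph{\bf Outline of the paper.}
Section~\ref{S:examples} recalls the earlier constructions on which ours is built and fixes notation. The invariant that tells our manifolds apart is introduced in section~\ref{S:invariant}. Sections~\ref{S:patterns}, \ref{S:reflection} and~\ref{S:fiber} supply the reflection groups and the group $\Phi$. Sections~\ref{S:filling} and~\ref{S:torus} deal with Dehn filling. The main theorem is proved in section~\ref{S:main}, and theorems~\ref{intro:continuum} and~\ref{intro:surface} are deduced from it in section~\ref{S:count}. Theorem~\ref{intro:convex} is proved in section~\ref{S:convex}.

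\section{Examples}\label{S:examples}

We borrow an idea from each of the following known examples. See~\cite{Kap2} for a survey.

\begin{ex}{\bf (Necklaces)}
Gromov, Lawson and Thurston~\cite{GLT} used chains of round balls along curves in $S^3$ to construct hyperbolic $4$--manifolds homotopy equivalent to closed surfaces. Knotted curves give manifolds that are not plane bundles.
\end{ex}

\begin{ex}{\bf (Wild spheres)}
Apanasov and Tetenov~\cite{AT} (see also~\cite{Ap}) found convex cocompact actions of closed hyperbolic $3$--manifold groups on $\HH^4$ whose limit sets are wild $2$--spheres. The quotients are interiors of homology cobordisms that are not products. Sections~\ref{S:patterns} and~\ref{S:reflection} give a version of this construction that can follow any graph in any conformal boundary.
\end{ex}

\begin{ex}{\bf (Fiber groups)}
Kapovich and Potyagailo~\cite{KP}, and then Bowditch and Mess~\cite{BM}, used fibrations of $3$--manifolds to produce finitely generated groups acting on $\HH^4$ for which the finiteness theorems of dimension three fail. As in their work, a fibration is what makes our group $\Phi$ finitely generated.
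\end{ex}

\begin{ex}{\bf (Iterated filling)}
Following Thurston, Bonahon and Otal~\cite{BO} constructed surface groups in $\Isom(\HH^3)$ with arbitrarily short geodesics by an infinite sequence of Dehn fillings. The effect of wrapping around a cusp that is then filled was exploited by Anderson and Canary~\cite{AC}.
\end{ex}

We write $\partial\HH^4=S^3=\R^3\cup\{\infty\}$ and regard $\HH^3$ as the upper half of $\R^3=\C\times\R$, so that $\Isom^+(\HH^3)\subset\Isom^+(\HH^4)$. A discrete group $\Gamma$ has limit set $\Lambda(\Gamma)$ and domain of discontinuity $\Omega(\Gamma)\subset S^3$. For torsion-free $\Gamma$ put
$$N(\Gamma)=\HH^4/\Gamma,\qquad Y(\Gamma)=\Omega(\Gamma)/\Gamma,\qquad \bar N(\Gamma)=N(\Gamma)\cup Y(\Gamma).$$
If $\Gamma$ is generated by a loxodromic element $c$, we write $\bar N(c)\cong S^1\times D^3$ and $Y(c)\cong S^1\times S^2$. A subset of $\HH^4\cup\Omega(\Gamma)$ {\it embeds} in the quotient if it is disjoint from its nontrivial translates.

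A knot complement is called hyperbolic if it has a complete hyperbolic metric of finite volume. By theorems of Myers~\cite{Mye} and Thurston, every free homotopy class of loops in $S^1\times S^2$ or $T^2\times\R$ contains a knot with hyperbolic complement.

\section{An invariant of free products}\label{S:invariant}

\begin{dfn}\label{essential}
Let $\Phi\subset\Isom^+(\HH^4)$ be torsion-free and discrete. A smooth compact solid torus $X\subset S^3$ is {\rm essential for $\Phi$} if the following hold.

{\rm(1)} For some $\epsilon>0$, the closure $C\subset\HH^4\cup S^3$ of the $\epsilon$--neighborhood of the convex hull of $S^3\setminus\Int X$ embeds in $\bar N(\Phi)$.

{\rm(2)} For some compact $K_0\subset N(\Phi)$, the meridian $\mu\subset\partial X$ has infinite order in $\pi_1(\bar N(\Phi)\setminus K_0)$.
\end{dfn}

\begin{prop}\label{invariant}
Let $X$ be essential for $\Phi$. Let $c,c'$ be loxodromic elements such that $X$ embeds in $Y(c)$ and in $Y(c')$, with hyperbolic exteriors $E$ and $E'$. Then $\gp{\Phi,c}=\Phi*\gp c$ and $\gp{\Phi,c'}=\Phi*\gp{c'}$ are discrete. If the isomorphism that fixes $\Phi$ and sends $c$ to $c'$ is induced by a proper homotopy equivalence of the quotient manifolds, then $\vol E=\vol E'$.
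\end{prop}

\begin{proof}
Let $\Sigma$ be the frontier of $C$ in $\HH^4$, and let $C^*$ be the closure of the complement of $C$. In the Klein model $C$ is a convex body. Radial projection from an interior point identifies $\Sigma$ with $\Int X$, and $C^*$ with a collar of $X$ pinched along $\partial X$. Each point of $C^*\cap\HH^4$ lies in a half-space whose ideal boundary is contained in $X$, so $C^*$ embeds in $\bar N(c)$. By Klein's combination theorem $\gp{\Phi,c}$ is a discrete free product, with quotient
$$N=N_1\cup_\Sigma N_2,\qquad N_1=N(\Phi)\setminus\Int C,\qquad N_2=N(c)\setminus\Int C^*.$$
Here $N_2\cong\bar N(c)\setminus E$. So there are arbitrarily large compact sets $K\subset N$ such that $N_2\setminus K\cong E\times(0,1)$, with $\Sigma\setminus K$ corresponding to $\partial X\times(0,1)$. Call such a set {\it good} if it also contains $K_0\cap N_1$.

For good $K$, the map $\pi_1(\partial X)\to\pi_1(N_1\setminus K)$ is injective. Indeed, the preimage of $N_1$ in $\HH^4$ lies in $C^*\cap\HH^4$, which retracts to $\Sigma$. Hence $\pi_1(\Sigma)$ injects in $\pi_1(N_1)$, and the kernel in question lies in $\gp\mu$. It is then trivial by~\ref{essential}(2). Thus one component of $N\setminus K$ has fundamental group
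$$J*_{\Z^2}\pi_1(E),$$
where $J$ maps into $\Phi\subset\pi_1(N)$ and $\pi_1(E)$ maps onto $\gp c$. The groups of the other components map into conjugates of $\Phi$. The same description applies to the quotient $N'$ of $\gp{\Phi,c'}$.

Let $h\colon N\to N'$ be the given equivalence and $h'$ a proper homotopy inverse. Choose a good $K\subset N$, and then a good $K'\subset N'$ with $h'(N'\setminus K')\subset N\setminus K$. Take a slice $E\times\{s\}$ so far out that its image under $h$ misses $K'$ and the homotopy $h'h\simeq\mathrm{id}$ keeps it outside $K$. Then $h$ embeds $\pi_1(E)$ in the fundamental group of a component of $N'\setminus K'$.

The manifold $E$ has no essential spheres, discs, annuli or tori, so $\pi_1(E)$ does not split over an abelian group. Its image in $\pi_1(N')$ is conjugate to $\gp{c'}$, which is not conjugate into $\Phi$. Therefore $\pi_1(E)$ is conjugate into the factor $\pi_1(E')$. By Mostow--Prasad rigidity $E$ finitely covers $E'$, so $\vol E\ge\vol E'$. The opposite inequality follows by symmetry.
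\end{proof}

\section{Patterns of balls}\label{S:patterns}

Let $\Gamma\subset\Isom^+(\HH^4)$ be torsion-free and discrete.

\begin{dfn}\label{pattern}
Let $T\subset Y(\Gamma)$ be a closed surface and $\tilde T\subset\Omega(\Gamma)$ its preimage. A {\rm pattern} on $T$ is a polyhedral decomposition of $T$ into triangles and squares, with a $\Gamma$--equivariant choice of closed round balls $B_v\subset\Omega(\Gamma)$ for the vertices $v$ of $\tilde T$, such that:

{\rm(1)} The balls $B_v$, $B_w$ meet orthogonally if $v,w$ span an edge, are externally tangent if $v,w$ are opposite corners of a square, and are disjoint otherwise.

{\rm(2)} If some of the balls meet pairwise, their vertices lie in one cell.

{\rm(3)} The dual cell $D_v$ of $v$ lies in $\Int B_v$, except for the centers of squares, which are the points of tangency.
\end{dfn}

We first describe Euclidean models, in which all edges have length $1$ and $B_v$ is the ball of radius $1/\sqrt2$ about $v$.

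A {\it ring} is a regular pentagon with unit sides. Its circumradius is $r=0.850\ldots$. A {\it tube} is a stack of coaxial rings at spacing $r$, each turned through $\pi/5$ from the previous one. Consecutive rings are joined by an antiprism of ten equilateral triangles. We may also insert in the middle of a tube a {\it prism}, that is, two aligned rings at distance $1$ joined by five squares. A {\it hub} is the surface of a regular icosahedron of large integer edge length $m$, subdivided into unit triangles. To attach a tube at a corner of a hub, delete the open star of the corner and use its link as the first ring. The tube points away from the center of the hub.

Condition (1) says that vertices not in a common cell are more than $\sqrt2$ apart. We check this in three cases.

In a tube such vertices are at least $2\cos(\pi/5)>1.6$ apart.

In a hub, two such vertices on equal or adjacent faces of the icosahedron are at least $\sqrt3\sin69^\circ>1.6$ apart, because the dihedral angle exceeds $138^\circ$. Suppose they lie on faces with only a corner in common, and neither lies on the face in between. Then the plane of symmetry of that face through the corner separates them, and each is at least $\cos(\pi/5)$ from this plane. Disjoint faces are far apart, since $m$ is large.

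At a junction, the remaining vertices of the hub lie below the first ring, at depth $0.525\ldots$ or at depth more than $1.05$. The only pairs that need attention consist of a vertex of the second ring and a vertex at depth $0.525\ldots$. The latter lies on a pentagon of inradius $1.376\ldots$. So the two differ by more than $1.37$ along the axis and by more than $0.52$ across it, and $1.37^2+0.52^2>2$.

Conditions (2) and (3) are immediate in each antiprism, prism and hub.

\begin{prop}\label{existence}
Let $\Delta\subset Y(\Gamma)$ be a smooth knot or a finite connected trivalent graph. After an arbitrarily small isotopy, $\Delta$ has a regular neighborhood $P$ whose boundary carries a pattern, with $P$ and all the balls arbitrarily close to $\Delta$. The cell structure is assembled from hubs and tubes, and the rings bound meridian discs of $P$. It can be chosen with or without prisms.
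\end{prop}

\begin{proof}
{\it Step 1: a flexible cable.} Let $u_1,u_2,u_3$ be the unit vectors pointing to the corners of one face of the icosahedron. Consider a periodic polygonal line in $\R^3$ whose edges have directions
$$u_1,\ u_2,\ u_1,\ u_3,\ u_1,\ u_2$$
in each period, and lengths much larger than $m$. Center a translate of the hub at each vertex, and join consecutive hubs by tubes. For suitable lengths the tubes fit, each with an odd number of antiprisms. If prisms are wanted, put one in each period. Call the result the {\it cable}, and let $t$ be its period vector.

Consider a ring with center $p$ and axis $u$. Its five spheres are orthogonal to the circle of radius $s=\sqrt{r^2-1/2}$ about $p$ in the plane of the ring. So the M\"obius rotations about this circle preserve each of the five balls. These rotations are generated by the vector field
$$\xi_{p,u}(z)=2\gp{z-p,u}(z-p)-|z-p|^2u+s^2u.$$
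We claim that the fields of the rings in one period span $\mathfrak{so}(4,1)$. Since $\xi_{p+\lambda u,u}=\xi_{p,u}-2\lambda(z-p)+\lambda^2u$, three rings of one tube give the fields $u$ and $z-p$. So the span contains all translations and the dilation. Modulo these,
$$\xi_{p+d,u}-\xi_{p,u}\equiv2\gp{z,d}u-2\gp{z,u}d,$$
which is a rotation in the plane $u\wedge d$. The pairs of parallel tubes $(1,3)$, $(3,5)$ and $(2,6)$ therefore give the rotations $u_1\wedge u_2$, $u_1\wedge u_3$ and, modulo the first, $u_2\wedge u_3$. The fields $\xi_{p,u_i}$ supply the last three dimensions.

Thus we can choose rings in one period, in their order along the cable and away from the prism, whose fields $\xi_1,\dots,\xi_q$ make
$$(\theta_1,\dots,\theta_q)\mapsto\exp(\theta_1\xi_1)\cdots\exp(\theta_q\xi_q)\eqno(*)$$
a submersion to $\Isom^+(\HH^4)$ at $0$.

{\it Step 2: a flat model.} For each edge of $\Delta$ take a thin cylinder about the segment $[0,t]$, and for each vertex a small ball about $0$. Glue the ends of the cylinders to the balls by orientation-preserving isometries whose linear parts preserve the icosahedron. Do this so that the three segments leave each center through three pairwise disjoint faces. This gives a flat handlebody $O$. If $\Delta$ is a knot, let $O$ be a thin cylinder modulo $t$.

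In the rescaled manifold $nO$, for $n$ large, lay $n$ periods of the cable along each edge. Each half of the polygonal line lies in the cone over one face, so the three cables at a vertex have only the central hub in common. We get a Euclidean pattern on the boundary of a regular neighborhood of a core of $nO$. Call the hubs at the ends of the periods {\it main}.

After adjusting $\Delta$ near its vertices, choose an orientation-preserving embedding $e\colon O\to Y(\Gamma)$ that takes the core onto $\Delta$ and has conformal derivative along the core. Let $e_n\colon nO\to Y(\Gamma)$ be the same map on the rescaled domain.

{\it Step 3: correction.} Cover $\Delta$ by finitely many M\"obius charts. For each main hub $h$, let $g_h$ be the similarity, in one of these charts, with the same $1$--jet as $e_n$ at the center of $h$. On neighborhoods of $h$ of any fixed size, $e_n^{-1}g_h$ tends to the identity in $C^1$ as $n\to\infty$, uniformly in $h$. Hence, for consecutive main hubs $h,h'$, the M\"obius transformation $g_h^{-1}g_{h'}$ has the form $(*)$, with the $\theta_i$ tending uniformly to $0$.

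Map the part of this period between the $i$th and $(i+1)$st chosen rings by $g_h\exp(\theta_1\xi_1)\cdots\exp(\theta_i\xi_i)$. The first part is mapped by $g_h$ and the last by $g_{h'}$. The two maps that apply to a chosen ring agree on each of its balls. So all orthogonalities and tangencies hold exactly. Pulled back by $e_n$, the new balls are uniformly close to the model balls, so balls that were disjoint remain disjoint. Patching the pieces of the surface near the chosen rings by a small isotopy gives the pattern.
\end{proof}

\begin{rmk}\label{uniform}
Suppose $\psi_j$ are embeddings of a neighborhood of $\Delta$ in manifolds $Y(\Gamma_j)$ which, in M\"obius charts, converge smoothly to the identity. The estimates of Step 3 for $\psi_j\circ e$ are uniform in $j$. So one value of $n$, and hence one cell structure on $P$, serves for all large $j$.
\end{rmk}

\section{Reflection groups}\label{S:reflection}

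Fix a pattern on $T=\partial P$ as in~\ref{existence}, and let $I$ be the set of vertices of $T$. Given a space $Z$ with closed subsets $Z_v$, $v\in I$, called mirrors, put
$$\D Z=(Z\times\Z_2^I)/\sim,\qquad (z,\sigma)\sim(z,\sigma+v)\ \text{ for }z\in Z_v.$$
This is the reflection construction of Davis~\cite{Dav}. Let $D_v^\circ$ be $D_v$ with small open squares about the centers of the square cells removed. Give $P$ the mirrors $D_v^\circ$. Choose a collar $T\times[0,1]\subset Y(\Gamma)\setminus\Int P$ with $T\times0=T$, and give $\bar N(\Gamma)$ the mirrors $D_v^\circ\times[0,1]$. Set
$$M=\D P,\qquad W=\D\bar N(\Gamma).$$

Let $P'\subset\Int P$ be a slightly smaller copy of $P$. Attaching an external collar does not change a manifold. So $\bar N(\Gamma)$ is homeomorphic to the union of $P\times[0,1]$ and a copy of $\bar N(\Gamma)$, glued along $P'\times1\cong P$, with $T\times[0,1]$ corresponding to $\partial P\times[0,1]$. Therefore
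\begin{equation}\label{model}
W\cong (M\times[0,1])\ \cup\ \bigl(2^{|I|}\text{ copies of }\bar N(\Gamma)\bigr),
\end{equation}
glued along the copies of $P'$ in $M\times1$. If $\pi_1(\Delta)\to\Gamma$ is an isomorphism, then $W$ deformation retracts to $M\times0$.

\begin{lem}\label{hyperbolic}
The interior of the compact orientable $3$--manifold $M$ is hyperbolic of finite volume. It is closed exactly when there are no prisms.
\end{lem}

\begin{proof}
Cut $P$ along the meridian discs bounded by the rings. The pieces are polyhedra dual to the icosahedron, to the subdivided icosahedron, and to the prism with both ends coned off. These complexes have no $3$--cycles, and no $4$--cycles without a diagonal, other than boundaries of cells. By Andreev's theorem~\cite{And} the pieces are right-angled polyhedra in $\HH^3$, with an ideal vertex for each square. By uniqueness and fivefold symmetry, the cutting faces are regular right-angled pentagons. So the pieces fit together, and the mirrors of $P$ are totally geodesic and meet at right angles.
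\end{proof}

\begin{prop}\label{reflection}
Suppose $\Lambda(\Gamma)$ has at least two points. The reflections in the spheres $\partial B_v$ generate a group $R$ such that $G=R\rtimes\Gamma$ is discrete. The kernel $G'$ of the natural map $G\to\Z_2^I$ contains $\Gamma$, is torsion-free and preserves orientation. There is a homeomorphism $N(G')\cong\Int W$ that extends by the identity to the part of $Y(\Gamma)$ away from the balls. If $\Gamma$ is convex cocompact and there are no prisms, then $G'$ is convex cocompact.
\end{prop}

\begin{proof}
Remove from $\HH^4\cup\Omega(\Gamma)$ the open balls $\Int B_v$ and the open half-spaces over them, and call the result $Q$. This is a right-angled polyhedron. By Poincar\'e's theorem it is a fundamental domain for the right-angled Coxeter group $R$. It follows that $G$ is discrete, that $G'$ has the stated properties, and that $N(G')=\D((Q\cap\HH^4)/\Gamma)$. The last assertion follows from compactness of $Q/\Gamma$. It remains to identify $Q/\Gamma$ and its mirrors.

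The rays that leave the convex hull of $\Lambda(\Gamma)$ along the fibers of the nearest point retraction are parametrized by their endpoints in $\Omega(\Gamma)$. The half-spaces miss the hull. A ray enters the half-space over $B_v$ exactly when its endpoint is in $\Int B_v$, and then it never leaves. Rescaling the rays gives a homeomorphism $Q/\Gamma\to\bar N(\Gamma)$. It takes the closed face $Q_v$ into $B_v$, and the union $U$ of the closed faces onto the union of the balls.

Assume first that there are no squares. Three faces that meet do so in a compactified geodesic, and two that meet do so in a strip between two such geodesics. In the Klein model $Q_v$ is a round $3$--ball with a cyclic chain of caps cut off, of which only consecutive ones meet. So $Q_v$ is the product of a polygon and an interval, and its sides are its intersections with the other faces. Choosing product structures in order of increasing dimension, we identify $U$ with an interval bundle over $T$, with $Q_v$ lying over $D_v$. The bundle is trivial by orientability.

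The families $\{Q_v\}$, $\{B_v\}$ and $\{D_v\}$ have the same nerve, and their nonempty intersections are contractible. Since $D_v\subset B_v$, the inclusion $T\subset U$ is homotopic to a section of the bundle. By~\cite{Wal} it is isotopic to a section. After an isotopy supported near the balls, $U$ is therefore the collar $T\times[0,1]$ and $Q_v=D_v\times[0,1]$.

Now suppose there are squares. Move a point of tangency to $\infty$. Near this point $Q$ is the product of a rectangle and a half-plane. Remove the part lying over the exterior of a large half-disc in the half-plane. This is an open cone neighborhood of the point, so its removal does not change the homeomorphism type of $Q/\Gamma$. From $N(G')$ it removes a product end, which does not change the interior. The point of tangency is replaced by a face of the form $\text{rectangle}\times[0,1]$ that is not a mirror. The preceding argument applies with these faces added to $U$.
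\end{proof}

\section{Fiber groups}\label{S:fiber}

We keep the notation of section~\ref{S:reflection}. Folding retracts $M$ onto $P$, so $\pi_1(P)\subset\pi_1(M)$ and $H_1(P)\subset H_1(M)$.

We use Agol's virtual fibering theorem in the following form (see~\cite[Theorem 5.1]{Ag2}, and~\cite{AFW} for the work of Agol and Wise that verifies its hypothesis in a finite cover). Given a nonzero class $\alpha\in H^1(M;\Z)$, there is a finite cover in which $\alpha$ lies in the closed cone over a fibered face of the Thurston norm ball. Recall from~\cite{Th2} that this cone is the set where the norm agrees with a certain linear functional bounded above by the norm. Every primitive integral class in its interior comes from a fibration over the circle.

\begin{prop}\label{fibration}
Let $x\in\pi_1(P)$ be represented by an embedded cycle of $\Delta$, and let $y\in\pi_1(P)$ be linearly independent of $x$ in homology. Then there is a subgroup $\pi'\subset\pi_1(M)$ of finite index and a fibered class $\phi\colon\pi'\to\Z$ that vanishes on $\pi'\cap\gp x$ but not on $\pi'\cap\gp y$.
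\end{prop}

\begin{proof}
Choose two rings on the cycle, far from each other and from hubs and prisms, and let $\Pi_1,\Pi_2\subset P$ be the pentagonal meridian discs they bound. The component $\Sigma_i$ of $\D\Pi_i$ containing $\Pi_i$ is a closed two-sided surface that meets the cycle once. Orient these surfaces so that their dual classes satisfy $\alpha_1(x)=1$ and $\alpha_2(x)=-1$. We claim that the Thurston norm satisfies
$$\|\alpha_1+\alpha_2\|=\|\alpha_1\|+\|\alpha_2\|.$$

Let $J$ be the contractible complex obtained by joining the centers of $\Pi_1$ and $\Pi_2$ by an arc. There is a map $P\to J$ that is the identity on both discs, sends each of the ten mirrors meeting them to the corresponding side, and is constant on the small squares. Reflecting $J$ in its ten sides gives a complex $J'$ made of disjoint closed surfaces joined by arcs. We get a map $M\to J'$ that is constant on each boundary torus and takes $\Sigma_1,\Sigma_2$ homeomorphically to two of these surfaces.

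Take a surface dual to $\alpha_1+\alpha_2$, map it to $J'$, cap off its boundary, and compress it along the preimages of the midpoints of the arcs. This does not increase its complexity $\chi_-$. The resulting closed surfaces map to each $\Sigma_i$ with total degree one. By Kneser's inequality for degrees of maps between surfaces,
$$\|\alpha_1+\alpha_2\|\ge|\chi(\Sigma_1)|+|\chi(\Sigma_2)|\ge\|\alpha_1\|+\|\alpha_2\|.$$
This proves the claim. The same argument proves it in a $d$--fold cover, where the total degrees are $d$.

Pass to a finite cover, with group $\pi'$, in which $\alpha_1+\alpha_2$ lies in a closed fibered cone. By the claim, both $\alpha_1$ and $\alpha_2$ lie in this cone. They have opposite signs on a generator of $\pi'\cap\gp x$. So the open cone meets the rational hyperplane of classes vanishing on this generator in a nonempty open subset. A generic rational class in that subset is nonzero on $\pi'\cap\gp y$.
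\end{proof}

\begin{prop}\label{meridian}
Suppose $\Gamma=\gp x*\gp y$, and a properly embedded $3$--ball splits the pair $(\bar N(\Gamma),P)$ as a boundary connected sum of $(V_x,P_x)$ and $(V_y,P_y)$. Here $V_x,V_y\cong S^1\times D^3$, and $P_x,P_y$ are solid tori carrying their fundamental groups $\gp x,\gp y$. Suppose the exterior of $P_x$ in $\partial V_x$ has incompressible boundary. Let $\Phi\subset\pi_1(M)=G'$ be the kernel of a class $\phi$ given by~\ref{fibration}.

Then a meridian $\mu\subset Y(\Gamma)$ of $P_x$, lying away from the balls and lifted to the base chamber, has infinite order in $\pi_1(\bar N(\Phi)\setminus K_0)$ for some compact $K_0\subset N(\Phi)$.
\end{prop}

\begin{proof}
In each copy of $\bar N(\Gamma)$ in~(\ref{model}), collapse the splitting ball onto the disc in which it meets $P$, and retract $V_y$ onto $P_y$. This maps $W$ onto $M\times[0,1]$ with copies of $V_x$ attached along solid tori. The map is a homotopy equivalence and takes boundary to boundary.

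Pass to the covers with group $\Phi$. The cover of $M$ is $S\times\R$, where $S$ is the fiber. Since $\phi$ vanishes on a power of $x$, the base copy of $V_x$ is covered by a compact manifold $V_1$, attached along a solid torus $P_1$. Let $(V_2,P_2)$ be its image under a nontrivial deck transformation that acts trivially on $H_1(S;\Z_2)$. Retract every other component of the preimage of the copies of $V_x$ onto its attaching region, by lifting a retraction $V_x\to P_x$. We obtain a proper map, taking boundary to boundary, from the cover of $W$ to
$$(S\times\R\times[0,1])\cup V_1\cup V_2.$$
Adding external open collars turns this into a proper map of the interiors. The interior of the source is $N(\Phi)$. The interior of the target is also the interior of the compact manifold $W_0=(S\times[-l,l]\times[0,1])\cup V_1\cup V_2$, for $l$ large. Let $K_0$ be the preimage of the complement of an open collar of $\partial W_0$. It suffices to show that the meridian of $P_1$ has infinite order in $\pi_1(\partial W_0)$.

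Put $Z=\partial(S\times[-l,l]\times[0,1])$. Then $\partial W_0$ is the union of $Z\setminus\Int(P_1\cup P_2)$ and two finite covers of the exterior of $P_x$. The latter have incompressible boundary. Suppose $\partial P_i$ compresses in the former. The core of $P_i$ has infinite order in $\pi_1(S)$, so the compressing disc is bounded by a meridian. Then some sphere in $Z$ meets one of the two cores once and misses the other. This is impossible, because the cores are homologous mod $2$. So both tori are incompressible in $\partial W_0$, and the result follows.
\end{proof}

\section{Dehn filling and cyclic groups}\label{S:filling}

Let $A\subset\Isom^+(\HH^3)$ be a discrete parabolic group of rank two with basis $a,b$. In suitable coordinates $a$ and $b$ are the translations of $\C$ by $1$ and $\tau$, and $Y(A)=(\C/A)\times\R$. Given $\tau_n\to\tau$, define loxodromic elements by
$$z\mapsto e^{\lambda}z+\frac{e^{\lambda}-1}{\lambda},\qquad \lambda=\lambda_n=\pm\frac{2\pi i}{\tau_n-n}.$$
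A {\it filling sequence} for $A$ is a sequence $c_n$ obtained from these by conjugating with isometries that tend to the identity. When a cusp with group $A$ is filled along the slopes $b-na$ as in Thurston's hyperbolic Dehn filling theorem, the images of $a$ form a filling sequence~\cite[Chapters 4, 5]{Th1}.

\begin{lem}\label{filling}
Let $c_n$ be a filling sequence for $A$, and let $k\subset Y(A)$ be a knot with hyperbolic complement.

{\rm(1)} There are embeddings $\psi_n\colon Y(A)\to Y(c_n)$, taking $a$ to $c_n$ in the fundamental group, whose lifts converge smoothly to the identity on compact subsets of $\R^3$.

{\rm(2)} For large $n$ the knots $\psi_n(k)$ have hyperbolic complements, and their volumes take infinitely many values.

{\rm(3)} If a solid torus $X\subset S^3$ embeds in $Y(A)$ as a regular neighborhood of $k$, then for large $n$ it embeds in $Y(c_n)$, with core isotopic to $\psi_n(k)$.
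\end{lem}

\begin{proof}
We may ignore the conjugations. The map
$$(z,s)\mapsto\Bigl(\frac{e^{\lambda z}-1}{\lambda},\ s|e^{\lambda z}|\Bigr)$$
of $\C\times\R$ is the universal covering of the complement of a vertical line, with deck group generated by the translation $\tau_n-n$. It carries the translation by $1$ to $c_n$, and it tends to the identity. Precomposing with the real linear map that takes $(1,\tau)$ to $(1,\tau_n)$ gives $\psi_n$. This proves (1) and (3).

The complement of the image of $\psi_n$ consists of two circles, each with meridian $b-na$. So $Y(c_n)\setminus\psi_n(k)$ is obtained by filling two cusps of $Y(A)\setminus k$ along this slope. By~\cite[Chapters 5, 6]{Th1} it is hyperbolic for large $n$, and its volume tends to $\vol(Y(A)\setminus k)$ while staying strictly smaller.
\end{proof}

\section{Limits of punctured torus groups}\label{S:torus}

Let $\alpha,\beta$ be simple closed curves meeting once on the punctured torus $S_{1,1}$. Let $L_0$ be $S_{1,1}\times\R$ with the curves $\alpha\times\{2j\}$ and $\beta\times\{2j+1\}$, $j\in\Z$, removed. Each integer level of $L_0$ is a thrice-punctured sphere. It is well known that the {\it block} between levels $i$ and $i+1$ has a hyperbolic structure with totally geodesic boundary, made from a regular ideal octahedron. Thus $L_0=\HH^3/H$, and the quotient of $L_0$ by the shift through two levels is a finite volume manifold $\HH^3/\hat H$.

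Choose a loxodromic $y\in\hat H$ represented by a loop that crosses each of the two level spheres once, going upward. Let $y^\pm$ be its fixed points. A lift of the loop runs through a chain of lifted blocks, with stabilizers $F_i\subset H$ satisfying $yF_iy^{-1}=F_{i+2}$. Each $F_i$ is free of rank two. Put $F=F_0$.

We next construct the line with its row of loops. Let $a\in F_{-1}$ be a parabolic element representing $\alpha$ at level $0$. Let $A\subset H$ be the rank two cusp group containing it, with basis $a,b$, where $b$ is the meridian. Choose coordinates in which $a$ is the translation by $1$ and the axis of $y$ is a semicircle centered at $0$. Let $\ell$ be the vertical ray from the top of this semicircle to $\infty$.

Since $F_{-1}$ is nonelementary, it moves a given horoball arbitrarily far from the axis of $y$. So, replacing $a$ by a conjugate in $F_{-1}$, we can make the radius of the semicircle as small as we like. The rays $y^j\ell$, $j\ne0$, lie within a distance from $0$ that is a fixed multiple of this radius. We may therefore assume that they and the axis lie, with their endpoints, in the interior of a round ball $\mathcal B\subset\R^3$ about $0$ that embeds in $Y(A)$.

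Choose a horoball $\mathcal H$ about $\infty$ so high that:
\begin{itemize}
\item $\mathcal H$ misses $\mathcal B$, and $y^j\mathcal H\subset\Int\mathcal B$ for $j\ne0$;
\item the translates of $\mathcal H$ by $\hat H\setminus A$ miss $\mathcal H$, $\ell$ and the axis of $y$.
\end{itemize}
Let $\kappa\subset Y(A)$ be a null-homotopic knot with hyperbolic complement. Place it high in $\mathcal H/A$, so that a lift $\tilde\kappa$ has its lowest point on $\ell$ and lies inside a round ball $\mathcal B'\subset\mathcal H$.

Consider the graph in $\HH^3/\hat H$ formed by the closed geodesic of $y$, the knot $\kappa$, and the segment of $\ell$ between them. Perturb it slightly outside the cusp so that it is embedded. It has a $y$--invariant lift $\Theta\subset\HH^3$, which is a line with the loops $y^j\tilde\kappa$ attached by arcs. Since $H\cap\gp y=1$, the graph $\Theta$ projects injectively to $L_0$.

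Let $U_1\subset U_2\subset U_3$ be thin closed $y$--invariant regular neighborhoods of $\Theta$, each in the interior of the next, such that $U_3$ also projects injectively to $L_0$. Put
$$X=\mathcal B\cup U_3,$$
with corners rounded. Only one arc and its loop $\tilde\kappa$ leave $\mathcal B$. Hence $X$ is a solid torus, and it embeds in $Y(A)$ as a regular neighborhood of $\kappa$.

\begin{prop}\label{family}
For every integer $p\ge1$ there are representations $\rho_\omega\colon F\to\Isom^+(\HH^3)$, $\omega\in\{0,1\}^{\mathbb N}$, with the following properties.

{\rm(1)} If $g\in F\setminus\{1\}$, then $\rho_\omega(g)(\Int U_2)$ is disjoint from $\Int U_2$.

{\rm(2)} If $\omega\ne\omega'$, there are $g\in F$ and $j\in p\Z$ such that $y^jX$ embeds in $Y(\rho_\omega(g))$ and in $Y(\rho_{\omega'}(g))$, with hyperbolic exteriors of different volumes. Here both images of $g$ are loxodromic.
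\end{prop}

\begin{proof}
Fix a point $o\in\HH^3$. Let $Z$ be a closed metric neighborhood of the axis of $y$ that contains the $1$--neighborhood of $U_3\cup\{o,a(o),b(o)\}$. Remove from $L_0$ shift-invariant neighborhoods of all cusps, so small that the preimage $\tilde L\subset\HH^3$ of the remainder $L$ contains $Z$. Fix a small $\epsilon>0$.

We fill the cusps at levels $1,2,\dots$ in turn, each along a slope of the form (meridian) $-\,n\cdot$(level curve), with $n$ large. After $k$ steps we shall have a hyperbolic manifold $L_k=\HH^3/\rho_k(H)$, where $\rho_k$ is induced by the fillings. We shall also have a $\rho_k$--equivariant map $f_k\colon\tilde L\to\HH^3$ such that:
\begin{itemize}
\item[(a)] $f_k$ descends to an embedding $L\to L_k$ that is locally isometric outside finitely many blocks;
\item[(b)] on $Z$, the uniform $C^1$ distance from $f_k$ to the inclusion is less than $\epsilon$;
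\item[(c)] on the end of $Z$ at $y^\pm$, the map $f_k$ is an isometry $h^\pm$ fixing $y^\pm$.
\end{itemize}
Start with the inclusions $\rho_0$ and $f_0$.

For the inductive step, consider the part of $L_k$ between levels $0$ and $k+2$. It has finite volume and totally geodesic boundary. Apply the Dehn filling theorem to its double. For large $n$, the filling of the cusp at level $k+1$ is hyperbolic with totally geodesic boundary, and these metrics converge smoothly on compact sets to the unfilled one. Thrice-punctured spheres are rigid, so the other blocks can be glued back unchanged. This gives maps $f^{(n)}$ that satisfy (a), for a set of blocks independent of $n$, and converge to $f_k$ on compact sets.

On two fixed ends of $Z$, the map $f^{(n)}$ is given by isometries $h_n^\pm\to h^\pm$. After composing $f^{(n)}$ with isometries that tend to the identity, we may assume that $h_n^\pm$ fixes $y^\pm$. An isometry near the identity that fixes $y^\pm$ is uniformly $C^1$ close to the identity on the corresponding end of $Z$, as one sees by placing $y^\pm$ at $\infty$. Applying this to $(h^\pm)^{-1}h_n^\pm$ shows that $f^{(n)}\to f_k$ uniformly in $C^1$ on all of $Z$. So any sufficiently large $n$ completes the step.

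Each filling amounts to cutting along a level surface and regluing by a power of a Dehn twist. Hence the part of $L_k$ between levels $0$ and $k+1$ is a product. It follows that $\rho_k$ is injective on $F$ and that
$$\rho_k(F)=\rho_k(F_1)=\dots=\rho_k(F_k).$$

If $\epsilon$ is small, (b) gives $U_2\subset f_k(U_3)$. By (a), $f_k(U_3)$ projects injectively to $L_k$. So $\rho_k|_F$ satisfies (1). We choose the successive $n$ so large that the representations $\rho_k|_F$ converge. Condition (1) is closed, so it holds for the limit.

It remains to make the construction branch. Let $j$ be a positive multiple of $p$ and let $k=2j-1$, so that the next cusp to be filled has group $\rho_k(y^jAy^{-j})$. By (b) and equivariance, the group $A'=y^{-j}\rho_k(y^jAy^{-j})y^j$ has generators close to $a,b$, uniformly in $j$. If $\epsilon$ is small, $X$ therefore embeds in $Y(A')$ with complement homeomorphic to $Y(A)\setminus\kappa$.

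Since $y^jay^{-j}\in F_k$, there is $g\in F$ with $\rho_k(g)=\rho_k(y^jay^{-j})$. This element does not depend on the next choice of $n$. As $n$ varies, the elements $y^{-j}\rho_{k+1}(g)y^j$ form a filling sequence for $A'$. By~\ref{filling} there are two arbitrarily large values of $n$ for which $y^jX$ embeds in $Y(\rho_{k+1}(g))$ with hyperbolic exteriors of different volumes. We continue the construction with both.

For a loxodromic element $c$, the condition that a given solid torus embeds in $Y(c)$ with a given exterior is open. So we can choose all later fillings large enough that these conditions persist in the limit. The branches of the resulting binary tree give the representations $\rho_\omega$. Property (2) holds at the step where two branches separate.
\end{proof}

\section{The Main theorem}\label{S:main}

\begin{thm}\label{main}
There is a finitely generated free group $\pi$ and a family of isomorphisms $\pi\to\Gamma_\omega$, $\omega\in\{0,1\}^{\mathbb N}$, onto discrete subgroups of $\Isom^+(\HH^4)$, such that:

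{\rm(1)} For $\omega\ne\omega'$, no proper homotopy equivalence $N(\Gamma_\omega)\to N(\Gamma_{\omega'})$ induces the identity of $\pi$.

{\rm(2)} Each $\Omega(\Gamma_\omega)$ has a $\Gamma_\omega$--invariant component.
\end{thm}

\begin{proof}
We use the notation of section~\ref{S:torus}.

{\it Step 1: the group $\Phi$.} Choose a small round ball $\mathcal B_0\subset\Int(U_1\cap\mathcal B')$ that meets $\Theta$ in an unknotted arc of $\tilde\kappa$. Let $\mathcal B_1,\mathcal B_2$ be disjoint round balls inside $\mathcal B_0$, and let $x$ be a loxodromic element taking the exterior of $\mathcal B_1$ onto the interior of $\mathcal B_2$. The ball $\mathcal B'$ embeds in $Y(y)$. So $\Gamma=\gp x*\gp y$ is discrete, and the hyperplane over $\partial\mathcal B'$ splits $\bar N(\Gamma)$ into $V_x\cong\bar N(x)$ and $V_y\cong\bar N(y)$.

Choose a knot $k\subset Y(x)$ that generates the fundamental group and has hyperbolic complement. Let $\Delta\subset Y(\Gamma)$ be obtained from $\Theta/\gp y$ by taking the connected sum of $\tilde\kappa$ with $k$ inside $\mathcal B_0$. This graph consists of two cycles, representing $x$ and $y$, joined by an arc that crosses $\partial\mathcal B'$ once. The exterior of $k\#\tilde\kappa$ in $\partial V_x$ is the union of the exteriors of $k$ and of $\tilde\kappa\subset S^3$ along an incompressible meridional annulus. So its meridian is not null-homotopic. All other slopes are essential already in $\partial V_x$. Hence this exterior has incompressible boundary.

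By~\ref{existence} there is a pattern with prisms along $\Delta$, all of whose balls lie in $\Int U_1$. Let $G$ be the group given by~\ref{reflection}, and let $\Phi=\ker\phi\subset G$, with $\phi$ as in~\ref{fibration}. The fiber has nonempty boundary, so $\Phi$ is free of finite rank. We have $\Phi\cap\gp y=1$, and some power $y^p$, $p\ge1$, normalizes $\Phi$.

Consider the region of $\HH^4\cup(S^3\setminus\{y^\pm\})$ outside the closed half-spaces over all the balls $B_v$, $y^j\mathcal B_1$ and $y^j\mathcal B_2$. It is disjoint from its translates by $G\setminus\gp y$, and in particular by $\Phi\setminus\{1\}$. All these balls lie in the compact set $\bar U_1=U_1\cup\{y^\pm\}\subset\Int X$. So $S^3\setminus\bar U_1$ embeds in $Y(\Phi)$, and $X$ satisfies~\ref{essential}(1). A meridian of $X$ near $\tilde\kappa$ is a meridian of $P_x$, so~\ref{essential}(2) follows from~\ref{meridian}. Thus $X$ is essential for $\Phi$, and so is $y^jX$ for every $j\in p\Z$.

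{\it Step 2: the groups $\Gamma_\omega$.} Take the representations given by~\ref{family} for this $p$, and put
$$\pi=\Phi*F,\qquad \Gamma_\omega=\gp{\Phi,\rho_\omega(F)}.$$
Let $O_1=S^3\setminus\bar U_1$ and $O_2=\Int U_2$. A nontrivial element of $\Phi$ maps $O_1$ into $U_1\subset O_2\setminus O_1$. A nontrivial element of $F$ maps $O_2$ into $\HH^3\setminus O_2\subset O_1\setminus O_2$. So every nontrivial element of $\pi$ moves the connected open set $O=O_1\cap O_2$ off itself. Therefore $\pi\to\Gamma_\omega$ is an isomorphism and $\Gamma_\omega$ is discrete.

Let $\omega\ne\omega'$, and take $g$ and $j$ as in~\ref{family}(2). A proper homotopy equivalence inducing the identity of $\pi$ would lift to a proper homotopy equivalence of the covers with group $\Phi*\gp g$. This contradicts~\ref{invariant}, applied to $y^jX$. So (1) holds.

{\it Step 3: an invariant component.} Put $O'=S^3\setminus(O_2\cup\{y^\pm\})$. The limit set of $\Gamma_\omega$ is the accumulation set of the orbit of a point $u\in O$. By Step 2, this orbit lies both in $\rho_\omega(F)(U_1\cup\{u\})$ and in $G(O'\cup\{u\})$. The set $\rho_\omega(F)U_1$ is closed in $\HH^3$, since the translates are uniformly separated. The set $GO'$ is closed in $\Omega(G)$, since $O'/\gp y$ is compact. Hence the open sets
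$$\Omega_1=\HH^3\setminus\rho_\omega(F)U_1,\qquad \Omega_2=\Omega(G)\setminus GO'$$
lie in $\Omega(\Gamma_\omega)$. Both contain $O$.

The set $\Omega_1$ is $\rho_\omega(F)$--invariant. It is connected, being the complement of a regular neighborhood of a graph. Next, remove from $Y(\Gamma)$ the image of $O'$, the handlebody $P$ and the balls of the pattern. What remains is connected, and its fundamental group maps onto $\Gamma$. Its preimage in $\Omega(\Gamma)$ is therefore a connected $\Gamma$--invariant subset of $\Omega_2$ containing $O$. This subset is joined in $\Omega_2$ to its mirror image across each sphere $\partial B_v$. So the component of $\Omega_2$ containing $O$ is $G$--invariant. Thus both $\Phi$ and $\rho_\omega(F)$ preserve the component of $\Omega(\Gamma_\omega)$ containing $O$.
\end{proof}

\section{Hyperbolic manifolds up to proper homotopy equivalence}\label{S:count}

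\begin{lem}\label{count}
For each $\omega$, let $G_\omega$ be a torsion-free discrete group containing $\Gamma_\omega$. Then any proper homotopy type occurs as $N(G_\omega)$ for only countably many $\omega$.
\end{lem}

\begin{proof}
Fix a manifold $N$. A proper homotopy equivalence $N(G_\omega)\to N$ gives an embedding $\pi\to\pi_1(N)$. If $\omega$ and $\omega'$ give the same embedding, then passing to covers yields a proper homotopy equivalence $N(\Gamma_\omega)\to N(\Gamma_{\omega'})$ that induces the identity of $\pi$. So $\omega=\omega'$ by~\ref{main}(1). There are only countably many homomorphisms from the finitely generated group $\pi$ to $\pi_1(N)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{intro:continuum}]
By~\ref{main}(2), the fundamental group of some component of $Y(\Gamma_\omega)$ maps onto $\Gamma_\omega$. As $\Gamma_\omega$ is free of rank at least two, this component contains an embedded trivalent graph whose fundamental group maps isomorphically to $\Gamma_\omega$. Apply~\ref{existence} to this graph, without prisms, and let $G_\omega\supset\Gamma_\omega$ be the group $G'$ of~\ref{reflection}. By~\ref{hyperbolic} and~(\ref{model}), the manifold $N(G_\omega)$ is homotopy equivalent to a closed hyperbolic $3$--manifold $M_\omega$. In fact $M_\omega$ is a component of its conformal boundary, and the inclusion of an open collar $M_\omega\times\R$ is a homotopy equivalence.

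There are countably many closed $3$--manifolds, and the continuum is not a countable union of smaller sets. So one manifold $M$ occurs as $M_\omega$ for $2^{\aleph_0}$ values of $\omega$. By~\ref{count}, the corresponding manifolds $N(G_\omega)$ represent $2^{\aleph_0}$ proper homotopy types.
\end{proof}

\begin{proof}[Proof of theorem~\ref{intro:surface}]
For a graph, apply~\ref{count} with $G_\omega=\Gamma_\omega$.

For a surface, choose a compact orientable surface $S$ and a map $S\to Y(\Gamma_\omega)$ that embeds $\partial S$ and induces an isomorphism $\pi_1(S)\to\Gamma_\omega$. As in~\cite{GLT}, cover each boundary curve by a cyclic chain of small round balls, with consecutive balls orthogonal and all others disjoint. (Lay balls of nearly equal size along the curve one at a time, and vary the size until the chain closes up.) By Poincar\'e's theorem, $\Gamma_\omega$ and the reflections in the lifts of these balls generate a discrete group. It is the fundamental group of the orbifold obtained by dividing $\partial S$ into mirrors meeting at right angles, one for each ball. Its subgroup $G_\omega=\pi_1(\D S)$ is a closed orientable surface group containing $\Gamma_\omega$. We conclude as before.
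\end{proof}

\section{Convex cocompact manifolds}\label{S:convex}

\begin{proof}[Proof of theorem~\ref{intro:convex}]
Let $c_n$ be a filling sequence for a parabolic group $A$ with basis $a,b$. Choose a knot $k\subset Y(A)$ that is homotopic to $a$ and has hyperbolic complement. The knot $k_n=\psi_n(k)$ of~\ref{filling} generates $\pi_1(Y(c_n))$. For large $n$ its exterior $E_n$ is hyperbolic, and $\vol E_n$ takes infinitely many values.

By~\ref{existence} and~\ref{uniform}, for large $n$ there are patterns without prisms along the knots $k_n$, all with the same cell structure on the solid torus $P$. So $M=\D P$ is a closed hyperbolic $3$--manifold independent of $n$. By~\ref{reflection} and~(\ref{model}), the interior of $W_n=\D\bar N(c_n)$ is a convex cocompact hyperbolic manifold homotopy equivalent to $M$.

Again by~(\ref{model}), $\partial W_n=M\sqcup M_n$. Here $M_n$ is obtained from $M$ by replacing the $2^{|I|}$ copies of $P'$ with copies of $E_n$. The cores of these solid tori have infinite order in $\pi_1(M)$ and $M$ is irreducible, so their exterior has incompressible boundary. Simplicial volume is additive under gluing along incompressible tori~\cite{Som}. Therefore
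$$\|\partial W_n\|=\mathrm{const}+2^{|I|}\,\frac{\vol E_n}{v_3},$$
where $v_3$ is the volume of the regular ideal tetrahedron. This takes infinitely many values. The proper homotopy type of $\Int W_n$ determines the homotopy type of $\partial W_n$, and hence its simplicial volume. So the manifolds $\Int W_n$ represent infinitely many proper homotopy types.
\end{proof}

\end{document}
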